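\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

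\begin{document}

\title[Torsion Points on Theta Divisors with CM]{Torsion Points on the Theta Divisors of Abelian Varieties with Complex Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the torsion points of all orders on the theta divisor, with their multiplicities, for all but finitely many principally polarized abelian varieties of any given dimension with nondegenerate complex multiplication by a maximal order. They are the points which the automorphisms force to lie on the divisor. When the only automorphisms are $\pm1$, these are the odd two-torsion points, and no even theta constant vanishes. The proof combines the Andr\'e--Oort theorem with a mean value computation on Shimura varieties of PEL type.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A symmetric theta divisor $\Theta$ on a simple abelian variety contains finitely many torsion points, by a theorem of Raynaud \cite{Raynaud}. Deciding which ones is a much more delicate matter. The odd two-torsion points are always among them. An automorphism can force further points onto $\Theta$, as in Beauville's examples with many vanishing theta constants \cite{Beauville}. There are sharp general bounds for the number of two-torsion points on $\Theta$ (\cite{PSM}), but they do not tell whether a given theta value is zero. The question is of particular interest for varieties with complex multiplication (CM), where quotients of these values are the classical source of class invariants.

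Earlier work on the CM case follows two lines. The first treats special curves by Galois-theoretic and $p$-adic methods. Coleman \cite{Coleman} and Boxall and Grant \cite{BG} found all the torsion points on some curves of genus two. In higher dimension, Anderson \cite{Anderson}, Grant \cite{Grant}, and Miyasaka and Yamazaki \cite{MY} excluded certain classes of torsion points from the theta divisors of Jacobians with multiplication by roots of unity. These methods use the geometry of the particular curve, and do not let the CM field vary in a fixed dimension.

The second line lets the field vary, but deals only with two-torsion points in dimension three, where the vanishing of an even theta constant characterizes the hyperelliptic Jacobians. Weng \cite{Weng} constructed such Jacobians for CM fields containing $i$, and her method was extended to other fields in \cite{BILV}. Dina, Ionica and Sijsling \cite{DIS} examined $547156$ sextic CM fields numerically. They found hyperelliptic Jacobians for only $19$ fields not containing $i$, and they pointed out the relevance of the Andr\'e--Oort conjecture. Their data suggest that a vanishing which no automorphism explains is a sporadic event.

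We prove that this is so in every dimension, and for torsion points of all orders at once. Our main result (theorem \ref{main}) implies that, {\em for each $g$, all but finitely many $g$-dimensional principally polarized abelian varieties with nondegenerate CM by a maximal order have the following property: the multiplicity of $\Theta$ at every torsion point is the least one allowed by the automorphisms.} Nondegeneracy is automatic for simple CM varieties of prime dimension, and for generic CM fields in any dimension. The order may be arbitrary if the field has no proper CM subfield. As far as we know, the statement is new for every $g\ge2$. Exceptions do occur, and our proof does not give a list of them.

The Andr\'e--Oort theorem for the universal abelian variety, due to Gao \cite{Gao} and Tsimerman \cite{Tsimerman}, reduces the problem to families. This kind of reduction is familiar from the work on Jacobians with CM (\cite{MO}, \cite{CO}), and Burungale and Hida \cite{BH} used it for the non-vanishing of $L$-values. We must then show that a Taylor coefficient of a theta function does not vanish identically on a given Shimura variety. This variety may be compact, so that no Fourier expansion is available. We compute instead the mean square of the coefficient with the Siegel--Weil formula. The method is that of Rallis for the non-vanishing of theta lifts (cf. \cite{JSLi}, \cite{HKS}, \cite{Yang}). Here it has to be carried out for one prescribed vector and on one connected component, and it turns out that the roots of unity give the only obstruction.

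The first two sections fix the notation and translate theta functions into adelic terms. We prove the non-vanishing theorem for families in section \ref{families}. In section \ref{special} we show that these families are the only special subvarieties through a nondegenerate CM point. The main theorem is proved in section \ref{torsion}, and its hypotheses are discussed in section \ref{hypotheses}. The last two sections spell out its consequences for curves of genus 2 and 3.

\section{Preliminaries on theta divisors}

\subsection{Theta functions}

Let $V$ be a $\Q$-vector space of dimension $2g$ with a symplectic form $\langle\,,\rangle$, and let $\Lambda\subset V$ be a self-dual lattice. We regard the Siegel space $\HH_g$ as the set of complex structures $J\in\Sp(V_\R)$ for which the hermitian form
$$
H_J(w,w')=\langle Jw,w'\rangle+i\langle w,w'\rangle
$$
is positive definite. Each $J$ gives a principally polarized abelian variety $A_J=(V_\R,J)/\Lambda$. All automorphisms are required to respect the origin and the polarization.

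A {\em semicharacter} is a map $\chi:\Lambda\to U(1)$ such that $\chi(\lambda+\lambda')=(-1)^{\langle\lambda,\lambda'\rangle}\chi(\lambda)\chi(\lambda')$. Up to a constant, there is exactly one non-zero entire function $\vartheta=\vartheta_{J,\chi}$ on $(V_\R,J)$ with
\begin{equation}\label{functional}
\vartheta(w+\lambda)=\chi(\lambda)\,e^{\pi H_J(w,\lambda)+\frac\pi2H_J(\lambda,\lambda)}\,\vartheta(w),\qquad\lambda\in\Lambda.
\end{equation}
Let $\Theta_{J,\chi}\subset A_J$ be its divisor. The map $\chi\mapsto\Theta_{J,\chi}$ is a bijection onto the set of theta divisors of the polarization, and the symmetric ones correspond to the real $\chi$. For $x\in V_\R$ we have
\begin{equation}\label{translate}
\Theta_{J,\chi}-x=\Theta_{J,\chi'},\qquad \chi'(\lambda)=\chi(\lambda)e^{2\pi i\langle x,\lambda\rangle}
\end{equation}
(see \cite[chapters 2 and 3]{BL}). Hence the multiplicity of a symmetric theta divisor at a torsion point is the order at $0$ of some $\vartheta_{J,\chi}$ with $\chi$ of finite order.

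\subsection{The expected multiplicity}

Let $\Aut_\chi(A_J)$ be the group of automorphisms $\zeta$ of $A_J$ which preserve $\Theta_{J,\chi}$, that is, which satisfy $\chi\circ\zeta=\chi$. It carries a character $\kappa$, defined by
$$
\vartheta_{J,\chi}\circ\zeta=\kappa(\zeta)\,\vartheta_{J,\chi}.
$$

\begin{definition}
Let $\Theta$ be a symmetric theta divisor on $A=A_J$, let $x\in A$, and write $\Theta-x=\Theta_{J,\chi}$. The {\em expected multiplicity} $d(x)$ is the least degree of a non-zero homogeneous polynomial $P$ on the complex vector space $(V_\R,J)$ such that $P\circ\zeta=\kappa(\zeta)P$ for all $\zeta\in\Aut_\chi(A)$.
\end{definition}

The leading form of $\vartheta_{J,\chi}$ at $0$ is such a polynomial, so that
$$
\mult_x\Theta\ge d(x).
$$
We have $d(x)>0$ if and only if $\kappa$ is non-trivial.

\begin{example}\label{pm1}
The group $\Aut_\chi(A)$ contains $-1$ if and only if $2x=0$, and then $\kappa(-1)$ is the parity of $x$. Thus, if $\Aut(A)=\{\pm1\}$, we have $d(x)=1$ at the $2^{g-1}(2^g-1)$ odd two-torsion points and $d(x)=0$ everywhere else.
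\end{example}

\subsection{Complex multiplication}

The {\em Hodge group} of $A_J$ is the smallest $\Q$-subgroup of $\Sp(V)$ whose real points contain the circle $\{e^{tJ}\}_{t\in\R}$. Suppose that $A=A_J$ is simple with CM, so that $K=\End(A)\otimes\Q$ is a CM field of degree $2g$. The Hodge group is then contained in
$$
T_K=\{t\in K^\times: t\bar t=1\},
$$
which is a maximal torus of $\Sp(V)$. One says that $A$ is {\em nondegenerate} if the two groups are equal.

\begin{definition}
A principally polarized abelian variety $A$ is {\em admissible} if it is simple with CM, it is nondegenerate, and $\End(A)$ contains the ring of integers of every CM subfield $E\subsetneq K$.
\end{definition}

\begin{example}\label{admissible}$\,$
\begin{itemize}
\item[a)] The last condition holds if $\End(A)$ is the maximal order of $K$.
\item[b)] A simple CM abelian variety of prime dimension is nondegenerate, by a theorem of Tankeev and Ribet (\cite{Ribet}, \cite{Yanai}).
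\item[c)] Suppose that $g\ge2$ and that the Galois closure of $K$ has the largest possible degree $2^gg!$. Then $T_K$ has no proper non-trivial $\Q$-subtorus and $K$ has no proper CM subfield. Hence $A$ is admissible whatever the order $\End(A)$ is. Since $K$ is not cyclotomic, we also have $\Aut(A)=\{\pm1\}$.
\end{itemize}
\end{example}

\section{Preliminaries on adelic theta functions}

\subsection{The Heisenberg representation}

We recall some material from \cite{Weil64} and \cite{Tata3}. Let $\A=\R\times\A_f$ be the adeles of $\Q$, and let $\psi$ be the character of $\A/\Q$ with $\psi(t)=e^{-2\pi it}$ on $\R$. For a $\Q$-group $G$ we write $[G]=G(\Q)\backslash G(\A)$.

Choose a symplectic basis of $V$, and let $\cS=\cS_\infty\otimes\cS_f$ be the Schwartz--Bruhat space of $\A^g$, with its $L^2$ inner product. For $w=(a,b)\in V_\A$, the operators
$$
\rho(w)\phi(t)=\psi(t\cdot b+\tfrac12a\cdot b)\,\phi(t+a)
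$$
satisfy $\rho(w)\rho(w')=\psi(\frac12\langle w,w'\rangle)\rho(w+w')$. We write $\rho=\rho_\infty\otimes\rho_f$. The functional
$$
\T(\phi)=\sum_{t\in\Q^g}\phi(t)
$$
is invariant under $\rho(w)$ for $w\in V$.

By the Stone--von Neumann theorem, each $h\in\Sp(V_\A)$ has an {\em intertwiner}: a unitary operator $\omega(h)$ on $\cS$, unique up to a scalar, with $\omega(h)\rho(w)\omega(h)^{-1}=\rho(hw)$. The same holds place by place. For rational $h$ there is a unique intertwiner preserving $\T$, which we call {\em normalized}. For instance, the normalized $\omega(-1)$ is $\phi(t)\mapsto\phi(-t)$.

\begin{lemma}\label{poisson}
Let $\phi\in\cS$, and consider the Schwartz--Bruhat function $\Phi(w)=(\rho(w)\phi,\phi)$ on $V_\A$.
\begin{itemize}
\item[a)] For every $h\in\Sp(V_\A)$ we have $|\T(\omega(h)\phi)|^2=\sum_{w\in V}\Phi(h^{-1}w)$.
\item[b)] For the Tamagawa measure, $\int_{V_\A}\Phi(w)\,dw=(\omega(-1)\phi,\phi)$.
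\end{itemize}
\end{lemma}

\begin{proof}
We have
$$
\Phi(a,b)=\int_{\A^g}\phi(t+a/2)\,\overline{\phi(t-a/2)}\,\psi(t\cdot b)\,dt.
$$
Poisson summation in $b$ gives {\it a}) for $h=1$, and the general case follows on replacing $\phi$ by $\omega(h)\phi$. By Fourier inversion, the integral in {\it b}) is $\int\phi(a/2)\overline{\phi(-a/2)}\,da$, and $|2|_\A=1$.
\end{proof}

\subsection{Taylor coefficients}

A semicharacter $\chi$ of finite order is constant on the cosets of $N\Lambda$ for some even $N$, so it extends to $\widehat\Lambda=\Lambda\otimes\widehat\Z$. Since $\widehat\Lambda$ is self-dual, there is a unit vector $\phi_\chi\in\cS_f$, unique up to a scalar, with
$$
\rho_f(\lambda)\phi_\chi=\chi(\lambda)\phi_\chi,\qquad\lambda\in\widehat\Lambda.
$$
The vectors $\rho_f(w)\phi_\chi$, with $w\in V$, span $\cS_f$.

For each $J\in\HH_g$, the Fock model realizes $\cS_\infty$ as a space of entire functions on $(V_\R,J)$, with
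$$
\rho_\infty(w)P(y)=e^{\pi H_J(y,w)-\frac\pi2H_J(w,w)}P(y-w).
$$
This realization is unique up to a scalar, and the polynomials are dense in it. Let $\cP_d(J)\subset\cS_\infty$ be the space of homogeneous polynomials of degree $d$. For $h\in\Sp(V_\R)$, the map $P\mapsto P\circ h^{-1}$, from the model of $J$ to that of $hJh^{-1}$, is an intertwiner of $h$. Hence
\begin{equation}\label{move}
\omega(h)\,\cP_d(J)=\cP_d(hJh^{-1}).
\end{equation}

\begin{lemma}\label{taylor}
Let $\chi$ be a semicharacter of finite order.
\begin{itemize}
\item[a)] The part of degree $d$ of the Taylor series of $\vartheta_{J,\chi}$ at $0$ vanishes if and only if $\T(P\otimes\phi_\chi)=0$ for all $P\in\cP_d(J)$.
\item[b)] Let $\zeta\in\Aut_\chi(A_J)$ and $P\in\cP_d(J)$ satisfy $P\circ\zeta=\kappa(\zeta)P$. Then the normalized operator $\omega(\zeta)$ fixes $P\otimes\phi_\chi$.
\end{itemize}
\end{lemma}

\begin{proof}
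{\it a}) Put $\ell(P)=\T(P\otimes\phi_\chi)$. The invariance of $\T$ gives
$$
\T(P\otimes\rho_f(w)\phi_\chi)=\ell(\rho_\infty(-w)P),\qquad w\in V.
$$
Hence $\ell\ne0$, and $\ell\circ\rho_\infty(\lambda)=\overline{\chi(\lambda)}\,\ell$ for $\lambda\in\Lambda$. The functions $k_w(y)=e^{\pi H_J(y,w)}$ satisfy
$$
k_{w+\lambda}=e^{\pi H_J(\lambda,w)+\frac\pi2H_J(\lambda,\lambda)}\rho_\infty(\lambda)k_w.
$$
Therefore the entire function
$$
\vartheta(w)=\overline{\ell(k_w)}=\sum_{d\ge0}\frac{\pi^d}{d!}\,\overline{\ell\left(H_J(\cdot,w)^d\right)}
$$
satisfies (\ref{functional}). The polynomials $H_J(\cdot,w)^d$ span $\cP_d(J)$, so the part of degree $d$ of $\vartheta$ vanishes exactly when $\ell$ vanishes on $\cP_d(J)$. In particular $\vartheta\ne0$, and $\vartheta$ is a multiple of $\vartheta_{J,\chi}$.

{\it b}) By the uniqueness of $\phi_\chi$ and of intertwiners, there is a constant $c$ with $\omega(\zeta)(Q\otimes\phi_\chi)=c\,(Q\circ\zeta^{-1})\otimes\phi_\chi$ for all $Q\in\cS_\infty$. Take $Q=k_w$ and apply $\T$. Since $k_w\circ\zeta^{-1}=k_{\zeta w}$, we get $\overline{\vartheta(w)}=c\,\overline{\vartheta(\zeta w)}$. Thus $c=\kappa(\zeta)$, and the assertion follows.
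\end{proof}

\section{Theta functions on families with multiplication}
\label{families}

\subsection{The non-vanishing theorem}

Let $E\subset\End(V)$ be a totally real field or a CM field, such that $\langle ew,w'\rangle=\langle w,\bar ew'\rangle$ for $e\in E$. Let $F$ be its maximal totally real subfield, and put $n=\dim_EV$. The form $\langle\,,\rangle$ is the trace of an $E$-valued form, which is alternating if $E=F$ and skew-hermitian otherwise. The words {\em isotropic} and {\em anisotropic} will refer to this $E$-valued form.

We denote by $G$ the centralizer of $E$ in $\Sp(V)$, and by $G'$ its derived group. If $E=F$, then $G=G'$ is the restriction of scalars to $\Q$ of a symplectic group over $F$. If $E\ne F$, then $G$ and $G'$ come in the same way from a unitary and a special unitary group. We fix $J_0\in\HH_g$ commuting with $E$, and we consider the family
$$
\HH_E=\{hJ_0h^{-1}: h\in G'(\R)\}.
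$$

\begin{theorem}\label{nonvanishing}
Assume that $\dim\HH_E>0$. If $E$ is a CM field, assume also that $\Lambda$ is stable under the ring of integers of $E$, and that $V$ is anisotropic in case $n=2$.

Let $\chi$ be a semicharacter of finite order, and let $\mu_\chi\subset\Aut_\chi(A_{J_0})$ be the group of roots of unity of $E$ which preserve $\chi$. Suppose that there is a non-zero $P\in\cP_d(J_0)$ with $P\circ\zeta=\kappa(\zeta)P$ for all $\zeta\in\mu_\chi$. Then, for some $J\in\HH_E$, the Taylor series of $\vartheta_{J,\chi}$ at $0$ has a non-zero part of degree $d$.
\end{theorem}

The proof occupies the rest of this section. Choose complex coordinates on $(V_\R,J_0)$ in which $E$ acts diagonally. Every monomial of $P$ transforms under $\mu_\chi$ as $P$ does, so we may suppose that $P$ is a monomial of norm one. We put
$$
\phi=P\otimes\phi_\chi,\qquad \Phi(w)=(\rho(w)\phi,\phi),\qquad \Psi(h)=|\T(\omega(h)\phi)|^2.
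$$
By lemma \ref{taylor},
\begin{equation}\label{fixed}
\omega(\zeta)\phi=\phi\qquad\mbox{for all }\zeta\in\mu_\chi.
\end{equation}

Suppose that the conclusion of the theorem is false. Then $\Psi$ vanishes on $G'(\R)$, by lemma \ref{taylor} and (\ref{move}). By lemma \ref{poisson}, the function $\Psi$ is continuous, left invariant under $G'(\Q)$, and right invariant under an open subgroup of $G'(\A_f)$. The group $G'$ is simply connected and almost $\Q$-simple, and $G'(\R)$ is not compact because $\dim\HH_E>0$. Strong approximation (\cite[theorem 7.12]{PR}) now gives
\begin{equation}\label{zero}
\Psi=0\quad\mbox{on }G'(\A).
\end{equation}
We shall see that (\ref{fixed}) and (\ref{zero}) are incompatible.

\subsection{The totally real case}

Let $E=F$. Siegel's mean value theorem for the symplectic group (\cite[chapter III]{WeilAdeles}) states that, for the invariant probability measure on $[G]$ and every Schwartz--Bruhat function $\Phi$,
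$$
\int_{[G]}\sum_{w\in V}\Phi(h^{-1}w)\,dh=\Phi(0)+\int_{V_\A}\Phi(w)\,dw.
$$
By lemma \ref{poisson}, the mean value of $\Psi$ is thus $1+(\omega(-1)\phi,\phi)$. If $-1\in\mu_\chi$, this equals $2$ by (\ref{fixed}). Otherwise $\phi$ and $\omega(-1)\phi$ are eigenvectors of $\rho_f(\widehat\Lambda)$ with different eigenvalues, so they are orthogonal and the mean value is $1$. In both cases we contradict (\ref{zero}).

From now on $E$ is a CM field. We have $n\ge2$, since $\dim\HH_E>0$.

\subsection{From the special unitary group to the unitary group}

Let $r$ be the Witt index of $V$. Our hypotheses imply that $r=0$ or $n-r>1$. This is Weil's criterion (\cite{Weil65}) for the convergence of
\begin{equation}\label{convergence}
\int_{[G]}\sum_{w\in V}|\Phi_1(h^{-1}w)|\,dh
\end{equation}
for all Schwartz--Bruhat functions $\Phi_1$.

\begin{lemma}\label{SUtoU}
The function $\Psi$ vanishes on $G(\A)$.
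\end{lemma}

\begin{proof}
Consider the positive measure on $V_\A$ given by
$$
m(\Phi_1)=\int_{[G']}\sum_{w\in V}\Phi_1(h^{-1}w)\,dh.
$$
We claim that it is invariant under $G(\A)$. It is a sum of measures indexed by the orbits of $G'(\Q)$ in $V$, and the claim is clear for the orbit $\{0\}$.

Let $w_0\ne0$, and let $B$ be its stabilizer in $G'$. This is an extension of a special unitary group by a unipotent group (either may be trivial). Hence $B(\A)$ is unimodular and $[B]$ has finite volume. The measure attached to the orbit of $w_0$ is
$$
\Phi_1\longmapsto\vol([B])\int_{B(\A)\backslash G'(\A)}\Phi_1(h^{-1}w_0)\,dh,
$$
and it is invariant under $G'(\A)$.

There is an anisotropic vector $e$ orthogonal to $w_0$. Indeed, if $w_0$ is anisotropic we find it in $w_0^\perp$. If $w_0$ is isotropic then $n\ge3$, and we find it in the complement of a hyperbolic plane containing $w_0$. Let $R\subset G$ be the torus which acts on $Ee$ by scalars of norm one and on $e^\perp$ trivially. Then $G=G'\rtimes R$, and $R$ fixes $w_0$ and normalizes $B$. An element of $R(\A)$ therefore acts on the above integral through its conjugation action on $B(\A)\backslash G'(\A)$. This multiplies the invariant measure by the adelic absolute value of a $\Q$-rational character of $R$. Since $R(\R)$ is compact, that character is trivial, and the claim is proved.

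By the claim and the decomposition $G=G'\rtimes R$, the integral (\ref{convergence}) is a positive multiple of $m(|\Phi_1|)$. Thus Schwartz--Bruhat functions are integrable for $m$. For $h_0\in G(\A)$, lemma \ref{poisson} and (\ref{zero}) now give
$$
\int_{[G']}\Psi(hh_0)\,dh=m(\Phi\circ h_0^{-1})=m(\Phi)=0.
$$
As $\Psi$ is continuous and non-negative, $\Psi(h_0)=0$.
\end{proof}

\subsection{The Siegel--Weil formula}

Let $Z=\{z\in E^\times:z\bar z=1\}$ be the centre of $G$. The letter $v$ will denote a place of $F$, with residue field of $q_v$ elements if $v$ is finite. We write $V_v=V\otimes_FF_v$, and $Z_v$ for the group of elements of norm one in $E_v=E\otimes_FF_v$. This group is compact unless $v$ splits in $E$. In that case its elements are the pairs $z=(t,t^{-1})$ with $t\in F_v^\times$, and we put $\ord z=\ord_vt$.

The spaces $V_v$ are mutually orthogonal, so that $\rho=\otimes_v\rho_v$. Since $\Lambda$ is a module over the integers of $E$, we have $\widehat\Lambda=\prod\Lambda_v$, where $\Lambda_v\subset V_v$ is self-dual and stable under the integers of $E_v$. The restriction $\chi_v$ of $\chi$ to $\Lambda_v$ is trivial for almost all $v$. As $P$ is a monomial, $\phi$ is a tensor product of unit vectors $\phi_v$. For finite $v$, the vector $\phi_v$ is characterized up to a scalar by $\rho_v(\lambda)\phi_v=\chi_v(\lambda)\phi_v$ for $\lambda\in\Lambda_v$.

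We need the following form of the Siegel--Weil formula.

\begin{theorem}[Weil, Ichino]\label{SW}
Assume that $n\ge3$, or that $n=2$ and $V$ is anisotropic. The intertwiners of $Z(\A)$ can be chosen to form a continuous unitary representation $\omega=\otimes\omega_v$ which is normalized on $Z(\Q)$, and there is a function $\eta=\prod\eta_v$ on $Z(\A)$, with the following properties.
\begin{itemize}
\item[a)] Each $\eta_v$ is continuous, positive and bounded. For almost all $v$ we have $\eta_v=1$ if $v$ is inert, and $\eta_v(z)=q_v^{-|\ord z|}$ if $v$ is split.
\item[b)] If $n$ is even, then $(\omega_v(z)\phi_v,\phi_v)=\eta_v(z)^{n/2}$ for almost all $v$.
\item[c)] The series
$$
\cE(z,s)=\sum_{u\in Z(\Q)}(\omega(uz)\phi,\phi)\,\eta(uz)^s
$$
converges absolutely for $s>0$, locally uniformly in $z$. There is a constant $c\ne0$ such that, uniformly on the compact group $[Z]$,
$$
\lim_{s\to0^+}\cE(z,s)=c\int_{[G]}\T(\omega(h)\omega(z)\phi)\,\overline{\T(\omega(h)\phi)}\,dh.
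$$
\end{itemize}
\end{theorem}

This is the Siegel--Weil formula for the pair $(U(1,1),G)$ and the function $\Phi$, restricted to a torus. It is \cite[th\'eor\`eme 5]{Weil65} for $n\ge3$ and \cite[theorem 1.1]{Ichino} for $n=2$; see also \cite[section 2]{CLi}.

We recall the dictionary, which is the usual doubling (\cite{JSLi}, \cite{HKS}). The group $U(1,1)$ is that of the hermitian plane $a\bar a-b\bar b$, and it contains $Z\times Z$. It acts on the Schwartz--Bruhat functions on $V_\A$ through Kudla's splitting \cite{Kudla}, in such a way that $(z,1)$ sends $\Phi$ to $w\mapsto(\rho(w)\omega(z)\phi,\phi)$. By the polarized form of lemma \ref{poisson}, the theta integral at $(z,1)$ is the integral in {\it c}). The isotropic lines of the plane are the graphs of the elements of $Z(\Q)$. Hence the Siegel Eisenstein series at $(z,1)$ is $\cE(z,s)$, where $\eta(z)$ is the absolute value of the Levi part of $(z,1)$ in the Iwasawa decomposition, and where the Siegel--Weil point has been moved to $s=0$. For even $n$ we take the splitting character to be trivial. Then {\it b}) says that the Siegel--Weil section is spherical at almost all places.

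\subsection{The local matrix coefficients}

We put $f_v(z)=(\omega_v(z)\phi_v,\phi_v)$. Let $Z_v^0$ be the maximal compact subgroup of $Z_v$, to which we give volume one. For infinite $v$ we set $C_v=Z_v$. For finite $v$ the group $Z_v^0$ preserves $\Lambda_v$, and we let $C_v$ be the stabilizer of $\chi_v$ in $Z_v^0$. This is an open subgroup, equal to $Z_v^0$ for almost all $v$.

In all cases there is a character $\varepsilon_v$ of $C_v$ with
$$
\omega_v(z)\phi_v=\varepsilon_v(z)\phi_v,\qquad z\in C_v.
$$
For infinite $v$ this holds because $P$ is a monomial, and for finite $v$ by the uniqueness of $\phi_v$.

If $v$ is split, the two idempotents of $E_v$ give a decomposition $V_v=V^+\oplus V^-$ into Lagrangian subspaces, on which $z=(t,t^{-1})$ acts by $t$ and $t^{-1}$. We have $\Lambda_v=L^+\oplus L^-$ with $L^\pm\subset V^\pm$, and $\chi_v$ restricts to a character $\chi^\pm$ of $L^\pm$. We call $v$ {\em free} if it is split and $\chi^+=\chi^-=1$. Almost all split places are free.

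\begin{lemma}\label{local}$\,$
\begin{itemize}
\item[a)] If $v$ is not free, then $f_v$ vanishes outside $C_v$.
\item[b)] If $v$ is free, then $C_v=Z_v^0$, and $\varepsilon_v$ extends to a unitary character of $Z_v$ such that $f_v(z)=\varepsilon_v(z)\,q_v^{-n|\ord z|/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
{\it a}) We may suppose $v$ finite. For $\lambda\in z\Lambda_v$, the vector $\omega_v(z)\phi_v$ is an eigenvector of $\rho_v(\lambda)$ with eigenvalue $\chi_v(z^{-1}\lambda)$. So $f_v(z)\ne0$ implies
\begin{equation}\label{agree}
\chi_v(z^{-1}\lambda)=\chi_v(\lambda)\qquad\mbox{for all }\lambda\in\Lambda_v\cap z\Lambda_v.
\end{equation}
For $z\in Z_v^0$ this means $z\in C_v$.

It remains to consider a split $v$ and $z=(t,t^{-1})$ with $\ord z\ne0$. By symmetry we may suppose that $\chi^+\ne1$. Since $f_v(z^{-1})=\overline{f_v(z)}$, we may also suppose that $\ord_vt<0$. Then $L^+\subset\Lambda_v\cap z\Lambda_v$, and (\ref{agree}) would make $\chi^+$ trivial on $(1-t^{-1})L^+=L^+$. Hence $f_v(z)=0$.

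{\it b}) The semicharacter $\chi_v$ is determined by $\chi^+$ and $\chi^-$, so it is fixed by $Z_v^0$. Realize $\rho_v$ on the functions on $V^+$, with $V^+$ acting by translations and $V^-$ by multiplication by characters. The characteristic function of $L^+$ is fixed by $\rho_v(L^+)$ and $\rho_v(L^-)$, so it is proportional to $\phi_v$. The operators
$$
\varphi(y)\longmapsto|t|_v^{-n/2}\varphi(t^{-1}y)
$$
form a unitary representation of $Z_v$ by intertwiners. They therefore differ from $\omega_v$ by a unitary character. Their matrix coefficient at $\phi_v$ is
$$
|t|_v^{-n/2}\,\frac{\vol(L^+\cap tL^+)}{\vol(L^+)}=q_v^{-n|\ord z|/2}.\qedhere
$$
\end{proof}

\subsection{End of the proof}

The group $C=\prod_vC_v$ is compact and open in $Z(\A)$, and it acts on $\phi$ by the character $\varepsilon=\prod\varepsilon_v$. An element of $C\cap Z(\Q)$ is a unit of $E$ all of whose conjugates have absolute value one, so it is a root of unity. It also preserves $\chi$. Thus $C\cap Z(\Q)=\mu_\chi$, and $\varepsilon$ is trivial on this group by (\ref{fixed}). It follows that there is a character $\xi$ of $[Z]$ with
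$$
\xi|_C=\varepsilon.
$$

For $s>0$ we unfold the series $\cE$:
$$
\int_{[Z]}\cE(z,s)\,\overline{\xi(z)}\,dz=\prod_vI_v(s),\qquad
I_v(s)=\int_{Z_v}f_v(z)\,\overline{\xi_v(z)}\,\eta_v(z)^s\,dz.
$$
By lemma \ref{SUtoU} and theorem \ref{SW},
\begin{equation}\label{limit}
\lim_{s\to0^+}\prod_vI_v(s)=0.
\end{equation}

We now compute this product with lemma \ref{local}. Each $f_v$ is integrable and each $\eta_v$ is bounded, so $I_v(s)\to I_v(0)$ as $s\to0^+$. If $v$ is not free, then $I_v(0)=\vol(C_v)>0$. If $v$ is free, then $\varepsilon_v(z)\overline{\xi_v(z)}=a_v^{\ord z}$ for some $a_v$ with $|a_v|=1$, and
$$
I_v(0)=\sum_{k\in\Z}a_v^k\,q_v^{-n|k|/2}=\frac{1-q_v^{-n}}{|1-a_vq_v^{-n/2}|^2}>0.
$$
Hence (\ref{limit}) remains true when we omit the factors in a finite set $S$ of places. For $S$ large enough and $v\notin S$, we have $I_v(s)=1$ if $v$ is inert, and
$$
I_v(s)=\frac{1-q_v^{-n-2s}}{|1-a_vq_v^{-n/2-s}|^2}
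$$
if $v$ is split.

If $n\ge3$, the product of these factors converges absolutely and uniformly for $s\ge0$. Its limit is positive, contradicting (\ref{limit}).

If $n=2$, part {\it b}) of theorem \ref{SW} allows us to suppose that $\varepsilon_v=1$ for $v\notin S$. Consider the unitary Hecke character $\nu(e)=\overline{\xi(e/\bar e)}$ of $E$, which is then unramified outside $S$. It takes the values $a_v$ and $\bar a_v$ at the two primes above a split $v\notin S$, and the value $1$ at the prime above an inert $v\notin S$. Therefore
$$
\prod_{v\notin S}I_v(s)=L^S(1+s,\nu)\prod_{v\notin S}(1-q_v^{-2-2s}).
$$
By Hecke's theorem, the partial $L$-function $L^S(1+s,\nu)$ has either a non-zero value or a pole at $s=0$. This contradicts (\ref{limit}) again, and theorem \ref{nonvanishing} is proved. \hfill$\Box$

\section{Special subvarieties through a nondegenerate CM point}
\label{special}

A {\em special domain} is a subset $X\subset\HH_g$ of the form $M(\R)^+\cdot J$, where $M$ is a connected reductive $\Q$-subgroup of $\Sp(V)$ containing the Hodge group of $A_J$. The special subvarieties of the Siegel modular varieties are the images of the special domains. We can always take for $M$ the {\em generic Hodge group} of $X$, that is, the smallest $\Q$-group containing the Hodge groups of all its points (cf. \cite{MO}).

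For the CM fields of example \ref{admissible} {\it c}), Chai and Oort \cite{CO} determined the special subvarieties through a CM point by looking at the roots of $M$. Their argument extends as follows.

\begin{proposition}\label{PEL}
Let $A_{J_0}$ be simple and nondegenerate, with CM field $K$, and let $X$ be a special domain of positive dimension containing $J_0$. Then $X=\HH_E$ for a subfield $E\subsetneq K$. If $E$ is a CM field and $\dim_EV=2$, then $V$ is anisotropic.
\end{proposition}

\begin{proof}
Let $M$ be the generic Hodge group of $X$, so that $T_K\subset M$. Let $E$ be the commutant of $M$ in $\End(V)$. It is contained in the commutant of $T_K$, which is $K$. Hence $E$ is a subfield of $K$, and it is totally real or CM. We have $E\ne K$, because otherwise $M=T_K$ and $X$ is a point. Let $G\supset M$ be the centralizer of $E$ in $\Sp(V)$. We shall prove that $M=G$.

The torus $T_K$ has $2g$ distinct weights $\pm e_1,\dots,\pm e_g$ on $V_\C$, and the roots of $\Sp(V_\C)$ are the non-zero differences of two weights. For two weights, write $\alpha\sim\beta$ if $\alpha=\beta$ or $\alpha-\beta$ is a root of $M$. This relation is symmetric because $M$ is reductive. It is transitive because a sum of two roots of $M$ which is a root of $\Sp(V_\C)$ is again a root of $M$. The sum of the weight spaces in an equivalence class is stable under $M$.

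Decompose $V_\C=\bigoplus V_\sigma$ according to the embeddings $\sigma:E\to\C$. The commutant of $M$ in $\End(V_\C)$ is $E\otimes\C$, so each $V_\sigma$ is an irreducible representation of $M$. Its weights therefore lie in a single equivalence class. A root vector of $G$ preserves every $V_\sigma$ and is non-zero on one of them. Hence each root of $G$ is a difference of two weights of some $V_\sigma$, and so it is a root of $M$. The groups $M\subset G$ are connected and reductive, with the same maximal torus and the same roots. Thus $M=G$ and $X=\HH_E$.

Suppose finally that $E$ is a CM field, $\dim_EV=2$ and $V$ is isotropic. At each infinite place $v$ the form on $V_v$ is indefinite, so an element $J\in X$ cannot act on $V_v$ as a scalar of $E_v\cong\C$. Its eigenvalues are then $i$ and $-i$, and $e^{tJ}$ has determinant one over $E_v$. Hence the Hodge groups of all the points of $X$ lie in $G'$, which contradicts $M=G$.
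\end{proof}

\section{Torsion points on theta divisors}
\label{torsion}

Let $\Gamma\subset\Sp(\Lambda)$ be the principal congruence subgroup of level $4$, and consider the universal abelian variety
$$
\pi:\cX=(\Lambda\rtimes\Gamma)\backslash(V_\R\times\HH_g)\longrightarrow\cA=\Gamma\backslash\HH_g.
$$
It is a mixed Shimura variety (cf. \cite{Pink}, \cite{Gao}). Its special points are the torsion points of the CM fibres. Each of its special subvarieties is the image of a set
\begin{equation}\label{mixed}
(y+V'_\R)\times X,
\end{equation}
where $X$ is a special domain, $y\in V$, and $V'$ is a subspace of $V$.

Gao reduced the Andr\'e--Oort conjecture for $\cX$ to a lower bound for the Galois orbits of the CM points of $\cA$, and Tsimerman proved this bound:

\begin{theorem}[\cite{Gao}, \cite{Tsimerman}]\label{AO}
The Zariski closure of any set of special points of $\cX$ is a finite union of special subvarieties.
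\end{theorem}

We can now prove our main result.

\begin{theorem}\label{main}
For every $g$ there is a finite set $\Sigma_g$ of isomorphism classes of principally polarized abelian varieties of dimension $g$ with the following property. If $A\notin\Sigma_g$ is admissible of dimension $g$, and $\Theta$ is a symmetric theta divisor on $A$, then
$$
\mult_x\Theta=d(x)\qquad\mbox{for every torsion point }x\in A.
$$
\end{theorem}

\begin{proof}
Fix a real semicharacter $\chi_0$. It is invariant under $\Gamma$, and the divisors $\Theta_{J,\chi_0}$ are the fibres of an algebraic divisor on $\cX$. Any two symmetric theta divisors differ by a two-torsion translation, so it is enough to consider these.

For $m\ge1$, let $Y_m\subset\cX$ be the set of points at which the theta divisor of the fibre has multiplicity at least $m$. The $Y_m$ form a decreasing sequence of Zariski closed sets with empty intersection, so only finitely many are non-empty. By theorem \ref{AO}, the special points of $Y_m$ lie in finitely many special subvarieties $W_{m,j}\subset Y_m$. We let $\Sigma_g$ consist of the abelian varieties corresponding to those $\pi(W_{m,j})$ which are single points.

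Let $A\notin\Sigma_g$ be admissible, and regard it as a fibre of $\pi$. Suppose that $x\in A$ is a torsion point with $m=\mult_x\Theta>d(x)$. Then $x$ lies in some $W_{m,j}$. This is the image of a set (\ref{mixed}), and $\dim X>0$ because $A\notin\Sigma_g$. Choose a point $(\tilde x,J_0)$ of that set above $x$. We have $\tilde x\in V$, since $x$ is a torsion point, and the image of $\{\tilde x\}\times X$ is contained in $Y_m$. By (\ref{translate}), the semicharacter $\chi=\chi_0\,e^{2\pi i\langle\tilde x,\cdot\rangle}$, which has finite order, satisfies
\begin{equation}\label{order}
\ord_0\vartheta_{J,\chi}\ge m>d(x)\qquad\mbox{for all }J\in X.
\end{equation}

By proposition \ref{PEL} we have $X=\HH_E$ for a proper subfield $E$ of the CM field of $A$. If $E$ is a CM field, then $\Lambda$ is stable under its integers because $A$ is admissible, and $V$ is anisotropic in case $n=2$. By the definition of $d(x)$, there is a non-zero $P\in\cP_{d(x)}(J_0)$ which transforms by $\kappa$ under $\Aut_\chi(A)$, and in particular under its subgroup $\mu_\chi$. Theorem \ref{nonvanishing} now gives a point $J\in X$ with $\ord_0\vartheta_{J,\chi}\le d(x)$, contradicting (\ref{order}).
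\end{proof}

\begin{corollary}\label{explicit}
Let $A\notin\Sigma_g$ be admissible of dimension $g$.
\begin{itemize}
\item[a)] If $\Aut(A)=\{\pm1\}$, then the only torsion points on a symmetric theta divisor are the $2^{g-1}(2^g-1)$ odd two-torsion points, and the divisor is smooth at all of them. Thus a theta constant of $A$ with rational characteristic vanishes only if the characteristic is half-integral and odd, and no gradient of an odd theta function vanishes at the origin.
\item[b)] If $A$ has no automorphism of order $4$, then at most one of its even theta constants vanishes.
\end{itemize}
\end{corollary}

\begin{proof}
Part {\it a}) follows from the theorem and example \ref{pm1}.

In {\it b}), the group $\Aut(A)\subset K^\times$ is cyclic of order twice an odd number. By the theorem, an even symmetric theta divisor through the origin is preserved by some $\zeta\ne1$ of odd order. The symmetric theta divisors form a torsor under $A[2]$, on which $1-\zeta$ is invertible. So this divisor is the only symmetric one preserved by $\zeta$, and by commutativity it is preserved by all of $\Aut(A)$. A second such divisor would be preserved by $\zeta$ as well, which is impossible.
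\end{proof}

By example \ref{admissible}, part {\it a}) applies to all orders in the CM fields whose Galois closure has degree $2^gg!$, for every $g\ge2$.

\section{A remark on the hypotheses}
\label{hypotheses}

Nondegeneracy was used only in proposition \ref{PEL}, to exclude the special domains which are not of the form $\HH_E$. Theorem \ref{nonvanishing} does not extend to those domains. Bouchet, Hanselman, Pieper and Schiavone \cite{BHPS} have found a Shimura curve of Mumford type whose general point is a hyperelliptic Jacobian of dimension four. Ten even theta constants vanish along this curve, although its very general member has endomorphism ring $\Z$.

The condition on $\End(A)$ was used to factor the vector $\phi$ over the places of $F$ and to compute its matrix coefficients. We do not know what the correct statement is for arbitrary orders in a field with proper CM subfields.

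Finally, the set $\Sigma_g$ comes from theorem \ref{AO}, and we obtain no bound for its size.

\section{Genus 2 curves}

Let $C$ be a curve of genus two, embedded in its Jacobian by means of a Weierstrass point. The image is a symmetric theta divisor. The torsion points on it form the {\em hyperelliptic torsion packet} of $C$.

\begin{theorem}
For all but finitely many complex curves of genus two whose Jacobian is simple with CM, the hyperelliptic torsion packet consists of the six Weierstrass points.
\end{theorem}

\begin{proof}
The CM field of a simple abelian surface has no imaginary quadratic subfield. Hence the Jacobian $A$ is admissible by example \ref{admissible} {\it b}), whatever its endomorphism ring is. If $\Aut(A)\ne\{\pm1\}$, then the CM field is cyclotomic and $\End(A)=\Z[\zeta_5]$, which leaves finitely many curves. In the remaining cases we apply corollary \ref{explicit}. The six odd two-torsion points are the Weierstrass points.
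\end{proof}

\begin{example}
The curve $Y^2=X^5+1$ has $18$ points in its hyperelliptic torsion packet (\cite{Coleman}, \cite{BG}). The six Weierstrass points and the two points $(0,\pm1)$ are the only points of the curve fixed by a non-trivial automorphism. The other ten points of the packet have $d(x)=0$. The Jacobian of this curve is admissible, so $\Sigma_2$ cannot be empty.
\end{example}

\section{Genus 3 curves}

Let $C$ be a curve of genus three with canonical class $K_C$, and let $W_2\subset\operatorname{Pic}^2(C)$ be the locus of effective classes. The torsion points of a symmetric theta divisor correspond to the classes $D\in W_2$ such that $2D-K_C$ is torsion.

\begin{theorem}
Let $C$ be a complex curve of genus three whose Jacobian is simple, with CM by the maximal order of a field $K$. With finitely many exceptions:
\begin{itemize}
\item[a)] If $C$ is a plane quartic and $2P+2Q-K_C$ is torsion, then either $2P+2Q$ is cut out by a line, or $P$ and $Q$ are fixed by an automorphism of $C$ of order three.
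\item[b)] If $C$ is hyperelliptic, then $i\in K$.
\end{itemize}
\end{theorem}

\begin{proof}
The Jacobian $A$ is admissible by example \ref{admissible}. We discard $\Sigma_3$ and the finitely many curves with $K=\Q(\zeta_7)$ or $\Q(\zeta_9)$. Then $\Aut(A)$ is cyclic of order $2$, $4$ or $6$.

{\it a}) By Torelli's theorem $\Aut(A)=\Aut(C)\times\{\pm1\}$, so $\Aut(C)$ has order $1$ or $3$. Let $D=P+Q$. The theta divisor $W_2-D$ passes through the origin, so by theorem \ref{main} it is preserved by a non-trivial automorphism. If it is preserved by $-1$, then $2D\sim K_C$. Otherwise it is preserved by some $\sigma\in\Aut(C)$ of order three, and $\sigma D\sim D$. As $C$ is not hyperelliptic, $\sigma D=D$, and $\sigma$ fixes both $P$ and $Q$.

{\it b}) An even theta constant of $A$ vanishes, so $\Aut(C)=\Aut(A)$ has order $4$ or $6$ by corollary \ref{explicit}. An automorphism of order three would induce one on $\mathbb{P}^1$ permuting the eight branch points, so both its fixed points on $\mathbb{P}^1$ would be branch points. It would then have exactly two fixed points on $C$, and the quotient curve would have genus one. This is impossible because $A$ is simple. Hence $\Aut(A)$ has order $4$, and $i\in K$.
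\end{proof}

Part {\it b}) accounts for the scarcity of examples observed in \cite{DIS}.

\begin{thebibliography}{99}

\bibitem{Anderson} Anderson, G. W., Torsion points on Jacobians of quotients of Fermat curves and $p$-adic soliton theory, \textit{Invent. Math.} {\bf 118} (1994), 475--492.

\bibitem{BILV} Balakrishnan, J. S., Ionica, S., Lauter, K., Vincent, C., Constructing genus-3 hyperelliptic Jacobians with CM, \textit{LMS J. Comput. Math.} {\bf 19} (2016), suppl. A, 283--300.

\bibitem{Beauville} Beauville, A., Abelian varieties associated to Gaussian lattices, in \textit{A celebration of algebraic geometry}, Clay Math. Proc. 18, 2013, 37--44.

\bibitem{BL} Birkenhake, C., Lange, H., \textit{Complex abelian varieties}, 2nd ed., Grundlehren Math. Wiss. 302, Springer, Berlin, 2004.

\bibitem{BHPS} Bouchet, T., Hanselman, J., Pieper, A., Schiavone, S., Mumford-type Shimura curves contained in the Torelli locus, arXiv:2510.00093.

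\bibitem{BG} Boxall, J., Grant, D., Examples of torsion points on genus two curves, \textit{Trans. Amer. Math. Soc.} {\bf 352} (2000), 4533--4555.

\bibitem{BH} Burungale, A., Hida, H., Andr\'e--Oort conjecture and nonvanishing of central $L$-values over Hilbert class fields, \textit{Forum Math. Sigma} {\bf 4} (2016), e20.

\bibitem{CO} Chai, C.-L., Oort, F., Abelian varieties isogenous to a Jacobian, \textit{Ann. of Math.} {\bf 176} (2012), 589--635.

\bibitem{Coleman} Coleman, R. F., Torsion points on Fermat curves, \textit{Compositio Math.} {\bf 58} (1986), 191--208.

\bibitem{DIS} Dina, B., Ionica, S., Sijsling, J., Isogenous hyperelliptic and non-hyperelliptic Jacobians with maximal complex multiplication, arXiv:2104.04919.

\bibitem{Gao} Gao, Z., Towards the Andr\'e--Oort conjecture for mixed Shimura varieties: the Ax--Lindemann theorem and lower bounds for Galois orbits of special points, \textit{J. reine angew. Math.} {\bf 732} (2017), 85--146.

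\bibitem{Grant} Grant, D., Torsion on theta divisors of hyperelliptic Fermat Jacobians, \textit{Compositio Math.} {\bf 140} (2004), 1432--1438.

\bibitem{HKS} Harris, M., Kudla, S. S., Sweet, W. J., Theta dichotomy for unitary groups, \textit{J. Amer. Math. Soc.} {\bf 9} (1996), 941--1004.

\bibitem{Ichino} Ichino, A., On the Siegel--Weil formula for unitary groups, \textit{Math. Z.} {\bf 255} (2007), 721--729.

\bibitem{Kudla} Kudla, S. S., Splitting metaplectic covers of dual reductive pairs, \textit{Israel J. Math.} {\bf 87} (1994), 361--401.

\bibitem{CLi} Li, C., Geometric and arithmetic theta correspondences, arXiv:2402.12159.

\bibitem{JSLi} Li, J.-S., Non-vanishing theorems for the cohomology of certain arithmetic quotients, \textit{J. reine angew. Math.} {\bf 428} (1992), 177--217.

\bibitem{MY} Miyasaka, Y., Yamazaki, T., Torsion points on hyperelliptic Jacobians via Anderson's $p$-adic soliton theory, arXiv:1111.2973.

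\bibitem{MO} Moonen, B., Oort, F., The Torelli locus and special subvarieties, in \textit{Handbook of moduli, vol. II}, International Press, 2013, 549--594.

\bibitem{Tata3} Mumford, D., \textit{Tata lectures on theta, III}, with M. Nori and P. Norman, Progr. Math. 97, Birkh\"auser, Boston, 1991.

\bibitem{PSM} Pareschi, G., Salvati Manni, R., 2-torsion points on theta divisors, arXiv:1907.07084.

\bibitem{Pink} Pink, R., A combination of the conjectures of Mordell--Lang and Andr\'e--Oort, in \textit{Geometric methods in algebra and number theory}, Progr. Math. 235, Birkh\"auser, Boston, 2005, 251--282.

\bibitem{PR} Platonov, V., Rapinchuk, A., \textit{Algebraic groups and number theory}, Academic Press, Boston, 1994.

\bibitem{Raynaud} Raynaud, M., Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion, in \textit{Arithmetic and geometry, vol. I}, Progr. Math. 35, Birkh\"auser, Boston, 1983, 327--352.

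\bibitem{Ribet} Ribet, K. A., Hodge classes on certain types of abelian varieties, \textit{Amer. J. Math.} {\bf 105} (1983), 523--538.

\bibitem{Tsimerman} Tsimerman, J., The Andr\'e--Oort conjecture for $\mathcal A_g$, \textit{Ann. of Math.} {\bf 187} (2018), 379--390.

\bibitem{Weil64} Weil, A., Sur certains groupes d'op\'erateurs unitaires, \textit{Acta Math.} {\bf 111} (1964), 143--211.

\bibitem{Weil65} Weil, A., Sur la formule de Siegel dans la th\'eorie des groupes classiques, \textit{Acta Math.} {\bf 113} (1965), 1--87.

\bibitem{WeilAdeles} Weil, A., \textit{Adeles and algebraic groups}, Progr. Math. 23, Birkh\"auser, Boston, 1982.

\bibitem{Weng} Weng, A., A class of hyperelliptic CM-curves of genus three, \textit{J. Ramanujan Math. Soc.} {\bf 16} (2001), 339--372.

\bibitem{Yanai} Yanai, H., On the rank of CM-type, \textit{Nagoya Math. J.} {\bf 97} (1985), 169--172.

\bibitem{Yang} Yang, T., Theta functions and Hecke $L$-functions, \textit{J. reine angew. Math.} {\bf 485} (1997), 25--53.

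\end{thebibliography}
\end{document}
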